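# Every polytope can be dissected into orthoschemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hadwiger asked in 1956 whether every Euclidean simplex can be dissected into finitely many orthoschemes. This was known in dimensions at most five. We prove it in every dimension, and deduce the spherical and hyperbolic versions.

## 1. Introduction

An *orthoscheme*, or path simplex, is a simplex whose vertices can be numbered $p_0,\dots,p_d$ so that the edges $p_i-p_{i-1}$ are pairwise orthogonal. A *dissection* of a $d$-polytope $P$ is a finite family of $d$-polytopes with disjoint interiors and union $P$.

Hadwiger [H] asked whether every simplex has a dissection into orthoschemes. The affirmative statement is known as Hadwiger's conjecture on orthoschemes [BKKŠ, Conjecture 23]. It was proved for $d=3$ by Lenhard [Le], for $d=4$ by Kharazishvili [Kh] (see also [T1]), and for $d=5$ by Tschirpke [T2], whose result also covers spherical and hyperbolic space. Decompositions with *signed* pieces exist in all dimensions and go back to Schläfli. In September 2026, Lotz [Lo, §1] recorded the problem as open for $d\ge6$.

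**Theorem 1.** *For every $d\ge1$, every $d$-dimensional convex polytope in $\mathbb R^d$ has a dissection into orthoschemes. The number of pieces needed is bounded on each compact family of nondegenerate simplices.*

In $\mathbb S^d$ or $\mathbb H^d$, an orthoscheme is a simplex whose facets can be numbered so that $F_i\perp F_j$ whenever $|i-j|\ge2$.

**Theorem 2.** *Every convex $d$-polytope in $\mathbb S^d$ and every compact convex $d$-polytope in $\mathbb H^d$ has a dissection into orthoschemes. Every convex $d$-polytope of finite volume in $\mathbb H^d$ has a dissection into orthoschemes with at most one ideal vertex each.*

As in Hadwiger's question, the dissections need not be face-to-face. A stronger form of the conjecture asks for a bound on the number of pieces that depends only on $d$. We do not prove that form.

**Method.** The centres of Section 2 resemble those of the key lemma in Kanda and Koizumi's work on iterated circumcenters [KK, Lemma 2.4]. They observe that the centres of a nested chain of faces are successive feet of perpendiculars, and they propagate a strict "same side" condition along the chain. We impose conditions of this kind on all chains of faces at once. Because the conditions are strict, having an orthoscheme dissection is an **open** property of a simplex.

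Openness allows smooth methods. We sweep out a simplex by a gradient flow tangent to all its faces. The flow is orthogonal to the level sets, so a suitable fine mesh consists of nearly right-angled thin simplices, together with long needles pointing at the critical points. Sections 2 and 3 dissect such simplices by induction on the dimension. Sections 4–6 construct the mesh.

Call a polytope *good* if it has a dissection into orthoschemes. Let $\mathrm H(n)$ be the statement that all Euclidean $n$-simplices are good. Both $\mathrm H(0)$ and $\mathrm H(1)$ are trivial. Simplices are always nondegenerate, and convergence of simplices means convergence of vertices. We write $\mathbb R_+=[0,\infty)$.

## 2. Centres

Let $Q$ be a convex polyhedron, possibly unbounded. A point $c\in Q$ is a *centre* of $Q$ if, for every nonempty face $F$ (including $Q$), the orthogonal projection $c_F$ of $c$ onto $\operatorname{aff}F$ lies in $\operatorname{relint}F$.

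Parts (a) and (b) of the next lemma are classical.

**Lemma 3.**

(a) *A simplex with a centre is good.*

(b) *Every interior point of an orthoscheme is a centre.*

(c) *If a $d$-simplex $S$ has a dissection into $N$ orthoschemes, then every simplex sufficiently close to $S$ has one into $(d+1)!\,N$ orthoschemes.*

*Proof.* (a) The points $c_F$ define a derived subdivision. It has one simplex $\operatorname{conv}(c_{F_0},\dots,c_{F_d})$ for each of the $(d+1)!$ complete flags of faces. The edge $c_{F_{k+1}}-c_{F_k}$ is orthogonal to $F_k$, which contains all the earlier edges. So these simplices are orthoschemes.

(b) Put $e_i=p_i-p_{i-1}$ and $y_i(x)=\langle x-p_0,e_i\rangle/|e_i|^2$, with $y_0=1$ and $y_{d+1}=0$. The barycentric coordinates are $\lambda_i=y_i-y_{i+1}$, so $\langle\nabla\lambda_i,\nabla\lambda_j\rangle\le0$ for $i\ne j$.

The projection of an interior point $c$ onto $\{\lambda_i=0\}$ is $c-t\nabla\lambda_i$ with $t>0$. This decreases no other barycentric coordinate, so the projection lies in the relative interior of the facet. Faces of orthoschemes are orthoschemes, so we may iterate.

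(c) Choose an interior point in each of the $N$ orthoschemes. Being a centre amounts to finitely many strict inequalities that depend continuously on the vertices. The chosen points therefore remain centres when the pieces are moved by an affine map close to the identity. Apply (a). ∎

We need a version of openness for simplices with one distant vertex. Let $T$ be a $(d-1)$-simplex in a $d$-dimensional Euclidean space, $d\ge2$, and let $u$ be a vector not parallel to $T$. Call $(T,u)$ *stable* if $\operatorname{conv}(T_k,o_k)$ is a good simplex for all large $k$ whenever
$$T_k\to T,\qquad |o_k|\to\infty,\qquad o_k/|o_k|\to u/|u|. \tag{1}$$
Equivalently, there are a neighbourhood $U$ of $(T,u)$ and a number $R_0$ such that $\operatorname{conv}(T',Ru')$ is a good simplex for all $(T',u')\in U$ and $R\ge R_0$.

Thus stability is an open condition. Also, if $T$ is dissected into simplices $T^i$ and every $(T^i,u)$ is stable, then $(T,u)$ is stable: transport the dissection affinely to $T_k$ and take cones.

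**Lemma 4.**

(a) *If $T+\mathbb R_+u$ has a centre, then $(T,u)$ is stable.*

(b) *If $\mathrm H(d-1)$ holds and $u\perp T$, then $(T,u)$ is stable.*

*Proof.* (a) Assume (1). Apart from the vertex $o_k$, the faces of $\operatorname{conv}(T_k,o_k)$ are the faces $F_k$ of $T_k$ and the cones $\operatorname{conv}(F_k,o_k)$. Their affine hulls converge to those of the corresponding faces $F$ and $F+\mathbb R_+u$ of $T+\mathbb R_+u$. The facet half-spaces converge too.

So the strict inequalities defining a centre persist for large $k$. The condition at the vertex $o_k$ is automatic. Apply Lemma 3(a).

(b) We may assume that $T$ is an orthoscheme. If $c\in\operatorname{relint}T$, then $c+u$ is a centre of $T+\mathbb R_+u$. ∎

## 3. Thin simplices

Fix a vector space $A\oplus B$, and let $\pi$ be the projection onto $A$. A *split metric* is an inner product $g=g_A\oplus g_B$. For $\delta>0$ put
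$$g^\delta=g_A\oplus\delta^2g_B .$$

**Lemma 5.** *Let $g$ be a split metric, and let $\sigma$ be a full-dimensional $g_A$-orthoscheme in $A$ with vertices $0,p_1,\dots,p_n$, listed in any order. Let $b_1,\dots,b_n\in B$. Let $\tau\subset B$ be a simplex and let $\rho\subset B$ be either $\{0\}$ or a ray $\mathbb R_+u$, with*
$$\dim(\tau+\rho)=\dim\tau+\dim\rho=\dim B.$$
*Suppose that $\tau+\rho$ has a $g_B$-centre $y$. If $\rho$ is a ray, suppose also that $g_B(y-b_i,u)>0$ for all $i$. Then*
$$Q=\operatorname{conv}(\tau,\,p_1+b_1,\dots,p_n+b_n)+\rho$$
*has a centre for $h^\delta$, for all split metrics $h$ in some neighbourhood of $g$ and all $\delta$ below some $\delta_0>0$.*

*Proof.* Let $E$ be an affine subspace and $c=c_A+c_B$ a point. Define the *two-step projection* of $c$ onto $E$ as follows. First project $c_A$ onto $\pi(E)$ using $g_A$. Then project $c_B$, using $g_B$, onto the fibre of $E$ over the point obtained. Here fibres are regarded as subsets of $B$.

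As $(h,\delta)\to(g,0)$, the $h^\delta$-orthogonal projection of $c$ onto $E$ tends to the two-step projection. Indeed, after minimizing the squared distance along each fibre, it remains to minimize
$$|x-c_A|_{h_A}^2+\delta^2q_h(x)$$
over $x\in\pi(E)$, where $q_h$ is a polynomial of degree at most two that depends continuously on $h$.

It therefore suffices to find a point whose two-step projection onto $\operatorname{aff}F$ lies in $\operatorname{relint}F$ for every nonempty face $F$ of $Q$. Fix $x\in\operatorname{int}\sigma$. We show that $c=\varepsilon x+y$ works for small $\varepsilon>0$. Both $x$ and $\varepsilon x$ are centres of $\sigma$, by Lemma 3(b).

The nonempty faces of $Q$ are
$$F=\operatorname{conv}\bigl(\tau',\ p_i+b_i\ (i\in I)\bigr)+\rho',$$
where $\tau'$ is a face of $\tau$, the sets $\tau'$ and $I$ are not both empty, and $\rho'$ is $\{0\}$ or $\rho$.

*Case $\tau'=\emptyset$.* The first step gives a point $\sum_I\lambda_ip_i$ with all $\lambda_i>0$ and $\sum_I\lambda_i=1$. The fibre of $F$ over it is $\sum_I\lambda_ib_i+\rho'$. This is either a point, or a ray whose relative interior contains the projection of $y$, because $g_B(y-b_i,u)>0$.

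*Case $\tau'\ne\emptyset$.* Now $\pi(F)$ contains $0$, so the first step is linear. It gives $\varepsilon\sum_I\mu_ip_i$, where the $\mu_i>0$ do not depend on $\varepsilon$ and $\sum_I\mu_i<1$. The fibre of $F$ is
$$\Bigl(1-\varepsilon\sum_I\mu_i\Bigr)\tau'+\varepsilon\sum_I\mu_ib_i+\rho' .$$
As $\varepsilon\to0$ it tends to the face $\tau'+\rho'$ of $\tau+\rho$. Since $y$ is a centre of $\tau+\rho$, it projects into the relative interior of the fibre for small $\varepsilon$.

In both cases the two-step projection has a positive coefficient on every vertex and ray generator of $F$. Hence it lies in $\operatorname{relint}F$. ∎

Fix $0\ne e\in B$, and let $\omega$ be a full-dimensional simplex in $A$. A *tent over $\omega$* is a simplex in $A\oplus\mathbb Re$ with two vertices over one vertex of $\omega$, and one vertex over each of the others.

If $a\le b$ are distinct affine functions on $\omega$, then the polytope
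$$\{x+te:\ x\in\omega,\ a(x)\le t\le b(x)\}\tag{2}$$
has a dissection into tents. To obtain it, start from the graph of $a$ and raise the vertices to the graph of $b$ one at a time, skipping those where $a=b$. For a prism this is the usual *staircase triangulation*.

**Lemma 6.** *Assume $\mathrm H(\dim A)$. Let $T$ be a tent and $\mathcal G$ a compact set of split metrics. There is $\delta_0>0$ such that the following hold for all $g\in\mathcal G$ and $0<\delta<\delta_0$.*

(a) *If $B=\mathbb Re$, then $T$ is good for $g^\delta$.*

(b) *If $B$ has the fixed basis $e,u$, then $(T,u)$ is stable for $g^\delta$.*

*Proof.* By compactness, it suffices to find a $\delta_0$ that works for all split metrics $h$ near one given $g$.

Dissect the base of $T$ into $g_A$-orthoschemes. The part of $T$ over each of them has the form (2), so it splits into tents. We may therefore assume, after a translation, that
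$$T=\operatorname{conv}(q,q',p_1+b_1,\dots,p_n+b_n),\qquad q,q',b_i\in\mathbb Re,$$
where $\operatorname{conv}(0,p_1,\dots,p_n)$ is a $g_A$-orthoscheme.

(a) Apply Lemma 5 with $\tau=[q,q']$ and $\rho=\{0\}$, and then Lemma 3(a).

(b) Name $q,q'$ so that $g_B(q'-q,u)\ge0$. Let $w\in q+\mathbb R_+u$ be the point with $g_B(q'-w,u)=0$. Let $T'$ be $T$ with the vertex $q$ replaced by $w$. For $h$ near $g$ and small $\delta$, two facts hold in the metric $h^\delta$.

- The pair $(T',u)$ is stable. To see this, apply Lemma 5 with $\tau=[w,q']$, $\rho=\mathbb R_+u$ and $y=\frac12(w+q')+Lu$ for a large $L$. Then use Lemma 4(a).
- If $w\ne q$, then $\operatorname{conv}(T,w)$ is good. Here we apply Lemma 5 to the right triangle $\tau=\operatorname{conv}(q,w,q')$, with $\rho=\{0\}$.

If $w=q$ we are done. Otherwise take $T_k,o_k$ as in (1), and let $q_k\to q$ be the corresponding vertices. Choose $w_k\to w$ on the edge $[q_k,o_k]$. Splitting this edge at $w_k$ dissects $\operatorname{conv}(T_k,o_k)$ into $\operatorname{conv}(T_k,w_k)$ and $\operatorname{conv}(T'_k,o_k)$, where $T_k'\to T'$. For large $k$, the first is good by Lemma 3(c), and the second is good by stability. ∎

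## 4. A gradient flow on a simplex

From now until the end of Section 6, $P\subset\mathbb R^d$ is a $d$-simplex with $d\ge2$.

**Lemma 7.** *There is a smooth function $f$ on a neighbourhood of $P$, with finitely many critical points in $P$, that has the following properties.*

(i) *At each point of each face $F$, the gradient $\nabla f$ is parallel to $F$.*

(ii) *For each critical point $o\in P$ there is an orthogonal splitting $\mathbb R^d=X\oplus Y$, with $X$ parallel to every face containing $o$, such that for small $x\in X$ and $y\in Y$,*
$$f(o+x+y)=f(o)-|x|^2+|y|^2.$$

*Proof.* Let $\pi_F$ be the orthogonal projection onto $\operatorname{aff}F$. By induction on $k$, we construct $f$ near the $k$-skeleton so that
$$f(z)=f(\pi_Fz)+|z-\pi_Fz|^2 \tag{3}$$
on a neighbourhood of each face $F$ of dimension at most $k$. Near a vertex $v$, put $f(z)=|z-v|^2$.

Let $F$ be a $k$-face with $k\ge1$. Identity (3) for the proper faces of $F$ has two consequences. By Pythagoras, (3) already holds for $F$ near $\partial F$. Also, $f|_F$ has no critical points in $\operatorname{relint}F$ close to $\partial F$.

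By the density of Morse functions, we can extend $f|_F$ from a smaller neighbourhood of $\partial F$ to all of $F$, with finitely many critical points in $\operatorname{relint}F$, all nondegenerate. At each of these, the Morse lemma gives an orientation-preserving local diffeomorphism of $\operatorname{aff}F$ that fixes the point and puts the function into the form $\text{const}+\sum\pm x_i^2$ in *orthonormal* coordinates. Such a germ extends to a diffeomorphism supported in an arbitrarily small ball. Compose $f|_F$ with these diffeomorphisms.

Now define $f$ near $F$ by (3). On sufficiently small neighbourhoods, the definitions for different $k$-faces overlap only where they all agree with the previous function. This completes the induction.

Identity (3) gives (i). It also shows that the critical points of $f$ in $\operatorname{relint}F$ are those of $f|_F$, and that they satisfy (ii) with $X$ parallel to $F$. ∎

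Choose $r>0$ so small that:

- the closed balls of radius $2r$ about the critical points are disjoint;
- each ball meets only those faces that contain its centre, and the formula in (ii) holds on it;
- the intervals $[\kappa-r^2,\kappa+r^2]$ about distinct critical values $\kappa$ are disjoint.

### Modification at saddles

Call a critical point $o$ a *saddle* if $X\ne0$ and $Y\ne0$. We change $f$ near each saddle so that parts of two level sets become round.

Put $\kappa=f(o)$, and write the points of the ball about $o$ as
$$o+R(\cos\alpha\;\theta+\sin\alpha\;\varphi),\qquad 0\le\alpha\le\pi/2,$$
with unit vectors $\theta\in X$ and $\varphi\in Y$. Then $f=\kappa-R^2\cos2\alpha$.

Choose a smooth function $\chi$ that equals $-1$ on $[0,\pi/8]$ and $1$ on $[3\pi/8,\pi/2]$, has $\chi'>0$ in between, and satisfies $\chi(\pi/2-\alpha)=-\chi(\alpha)$. Choose a smooth function $\beta$ with values in $[0,1]$ and support in $(r/2,2r)$, such that $\beta(R)=1$ exactly when $R=r$. Replace $f$ on the ball by
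$$f=\kappa+R^2\bigl((\beta(R)-1)\cos2\alpha+\beta(R)\chi(\alpha)\bigr).$$

This function is smooth. It has no new critical points, for the following reasons.

- If $0<\alpha<\pi/2$ and $R\ne0,r$, then $\partial_\alpha f>0$.
- If $R=r$, then $\partial_Rf=2r\chi(\alpha)$ and $\partial_\alpha f=r^2\chi'(\alpha)$, and these do not both vanish.
- On the axes $\alpha=0$ and $\alpha=\pi/2$, we have $f=\kappa-R^2$ and $f=\kappa+R^2$ respectively.

The gradient at $o+x+y$ is a linear combination of $x$ and $y$, so (i) still holds.

From now on $f$ is the modified function, and "the flow" is its gradient flow. By (i), the flow preserves every face of $P$. In the ball about a saddle it keeps $\theta$ and $\varphi$ fixed. It acts on $(R,\alpha)$ as a planar gradient flow in polar coordinates.

### Handles

At a saddle, consider the planar trajectory $\gamma$ starting at $(R,\alpha)=(r,\alpha_0)$, where $0<\alpha_0<\pi/8$. If $\alpha_0$ is small enough, it follows the axis $\alpha=0$ into the region $R<r/2$, with $R$ decreasing. There it runs along a hyperbola $|x||y|=\text{const}$ to the diagonal $\alpha=\pi/4$. By symmetry, it then continues along its mirror image to $(r,\pi/2-\alpha_0)$, where we stop it.

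Along $\gamma$, the function $f$ rises from $\kappa-r^2$ to $\kappa+r^2$. The derivative of $\alpha$ along $\gamma$ is positive except at the two endpoints. The small number $\alpha_0$ will be chosen for each saddle in Section 5.

Let $s\le r^2$ be close to $r^2$. Consider the following three planar arcs:

- the arc $\{R=r,\ \alpha\le\alpha_0\}$, moved along the flow from level $\kappa-r^2$ to level $\kappa-s$;
- the part of $\gamma$ between the levels $\kappa-s$ and $\kappa+s$;
- the mirror image of the first arc, which lies at level $\kappa+s$.

The points of $P$ in the ball whose coordinates $(R,\alpha)$ lie on these arcs form, respectively, the *lower cap*, the *wall* and the *upper cap* of $o$. The intersection of a cap with the wall is its *rim*.

At a critical point with $X=0$ there is only an upper cap, namely $P\cap\{|z-o|^2=s\}$. If $Y=0$, this set is a lower cap instead. In every case, the *handle* of $o$ is the cone with apex $o$ over its caps and wall.

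Together, the three arcs form a continuous graph $R=R(\alpha)$ over $[0,\pi/2]$. So each handle is a neighbourhood of $o$ in $P$, and its frontier in $P$ consists of the caps and the wall. We record two properties.

**(R)** For $s=r^2$, the caps lie on a sphere centred at $o$.

**(T)** For $s<r^2$ close to $r^2$, the rays from $o$ are transverse to the caps and to the wall, including along the rims.

For the caps, (T) follows from (R) by continuity. For the wall, it holds because the endpoints of $\gamma$ have been removed.

### Blocks

Write $N(t)=P\cap f^{-1}(t)$. A *block* is a nonempty set swept out by the flow in one of the following ways.

- For consecutive critical values $\kappa<\kappa'$, sweep $N(\kappa+s)$ up to level $\kappa'-s$.
- For a critical value $\kappa$, sweep the closure of the complement of the lower caps in $N(\kappa-s)$ up to level $\kappa+s$.

Walls consist of trajectory segments. A trajectory can therefore enter a handle only through its lower cap, and leave only through its upper cap.

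Consequently a block of the second kind contains no critical point. Its top is the closure of the complement of the upper caps in $N(\kappa+s)$, and it meets the handles exactly in their walls. Thus $P$ is the union of the blocks and the handles, glued along level sets, caps and walls.

## 5. Compatible triangulations of the level sets

A *smooth triangulation* of a compact set is a homeomorphism from a finite simplicial complex onto that set which is a smooth embedding on each closed simplex. We use the following theorem [M, Theorem 10.6].

> *Every compact smooth manifold has a smooth triangulation. If the manifold has a boundary, then any smooth triangulation of the boundary extends to one of the manifold.*

**Lemma 8.** *Let $M$ be a compact smooth manifold with corners. Every smooth triangulation of $\partial M$ extends to one of $M$ in which $\partial M$ is a full subcomplex.*

*Proof.* Locally $M=\{x_1,\dots,x_k\ge0\}$. Using partitions of unity, choose a vector field $\zeta$ that points strictly inward along $\partial M$. Likewise choose a smooth function $\psi\ge0$ that is locally a positive multiple of $x_1\cdots x_k$. Locally,
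$$\zeta(\log\psi)=\sum_i\zeta(x_i)/x_i+O(1).$$
Hence, for small $\varepsilon$, we have $\zeta\psi>0$ on $\{0<\psi\le\varepsilon\}$. So $M'=\{\psi\ge\varepsilon\}$ is a smooth manifold with boundary.

Following $\zeta$ from $\partial M$ to $\partial M'$, with time rescaled, gives a homeomorphism $\partial M\times[0,1]\to\{\psi\le\varepsilon\}$. It is a smooth embedding on $\sigma\times[0,1]$ for each simplex $\sigma$ of $\partial M$. Indeed, the hitting time is smooth by transversality, and a strictly inward vector is not tangent to a simplex contained in $\partial M$.

Give these prisms their staircase triangulations, using one ordering of all the vertices. This triangulates $\partial M'$ smoothly, and the quoted theorem extends the triangulation over $M'$. ∎

**Lemma 9.** *Take $s=r^2$. The numbers $\alpha_0$ and smooth triangulations of all the sets $N(\kappa\pm r^2)$ can be chosen so that:*

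- *caps, rims, bottoms and tops of blocks, and intersections with faces of $P$ are subcomplexes;*
- *the flow carries the triangulation of the bottom of each block to that of its top.*

*Proof.* By a *decomposition* of a level set we mean a finite family of compact smooth submanifolds with corners of $\mathbb R^d$, called *pieces*, with three properties. Their interiors (as manifolds) partition the level set. The boundary of each piece is a union of pieces. The intersection of the level set with each face of $P$ is a union of pieces.

We construct decompositions in order of increasing level. The lowest level set is empty. We pass from $N(\kappa+r^2)$ to $N(\kappa'-r^2)$ by copying all pieces along the flow.

Suppose that $N(\kappa-r^2)$ has been decomposed. For each saddle of value $\kappa$, the function $\alpha$ is smooth on the open subset $\{R=r,\ 0<\alpha<\pi/8\}$ of this level set. By Sard's theorem, choose a sufficiently small $\alpha_0$ that is a regular value of $\alpha$ on every stratum of every piece.

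Cut each piece into its intersections with the lower caps, with their rims, and with the closure of the complement of the caps. By transversality, these intersections are manifolds with corners and again form a decomposition. Make the same cuts in all earlier copies of the pieces. The earlier level sets remain decomposed, because a piece is always copied together with its boundary.

Next, copy the pieces in the closure of the complement of the caps to $N(\kappa+r^2)$. Add the nonempty sets $D\cap F$ as new pieces, where $D$ is an upper cap and $F$ is a face of $P$. The boundary of $D\cap F$ is the union of $D\cap\partial F$ and the part of the rim lying in $F$. The former is a union of new pieces, and the latter is a union of copied pieces. This gives a decomposition of $N(\kappa+r^2)$.

Once all levels have been treated, triangulate the pieces in order of increasing dimension. For each piece, apply Lemma 8 to its earliest copy and transport the result to the later copies. ∎

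Transporting these triangulations along the flow gives triangulations with the same properties for every $s\le r^2$ close to $r^2$.

## 6. Proof of Theorem 1

Assume $\mathrm H(d-1)$ and $\mathrm H(d-2)$. We prove that $P$ is good.

By Lemma 9, each block has a parametrization
$$\Psi:|K|\times[0,1]\to P,$$
where $K$ is a pure $(d-1)$-dimensional complex. The curves $\Psi(x,\cdot)$ are trajectories, and $f(\Psi(x,t))$ is an affine function of $t$ alone. For each simplex $\omega$ of $K$, the map $\Psi$ is a smooth embedding of $\omega\times[0,1]$. Since gradients are orthogonal to level sets,
$$\partial_t\Psi\ \perp\ \text{all derivatives of $\Psi$ along $\omega$}. \tag{4}$$
The complexes $K$ do not depend on $s$, and the maps $\Psi$ depend smoothly on $s$.

A cap is a union of sets $\Psi(\omega\times\{0\})$ or $\Psi(\omega\times\{1\})$ with $\dim\omega=d-1$. A wall is a union of sets $\Psi(\omega\times[0,1])$ with $\dim\omega=d-2$. When $\Psi(z)$ lies on a cap or the wall of $o$, put $u_z=o-\Psi(z)$.

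We use the edgewise subdivision [F, EG]. Order the vertices of the complexes $K$, consistently with their identifications. The $m$-th edgewise subdivision identifies each $n$-simplex $\omega$ with $\{1\ge y_1\ge\dots\ge y_n\ge0\}$, and cuts it by the hyperplanes $y_i\in\frac1m\mathbb Z$ and $y_i-y_j\in\frac1m\mathbb Z$.

These subdivisions agree on common faces. Each small $n$-simplex has the form $x+m^{-1}\omega'$, where $\omega'$ belongs to a finite list of *model simplices* of $\omega$. The list does not depend on $m$, and each model has a vertex at $0$.

We now choose three parameters $s$, $\delta$ and $m$, in that order.

**Step 1: the caps.** Let $\omega$ be a $(d-1)$-simplex of a cap, let $z$ be a point of the corresponding set $\omega\times\{0\}$ or $\omega\times\{1\}$, and let $\omega'$ be a model of $\omega$. Consider the pair
$$\bigl(D\Psi_z(\omega'\times\{0\}),\ u_z\bigr). \tag{5}$$
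For $s=r^2$, all these pairs are stable, by (R) and Lemma 4(b). They form a compact family that varies continuously with $s$, and stability is open. Fix $s<r^2$ so close to $r^2$ that all the pairs (5) are stable and (T) holds.

**Step 2: the blocks and walls.** Put $J_\delta(\xi,t)=(\xi,\delta t)$. A *model tent* of $\omega$ is a tent in any staircase triangulation of $\omega'\times[0,1]$, where $\omega'$ is a model of $\omega$. There are finitely many model tents. Let $A$ denote the direction space of $\omega$.

First let $\omega$ be a $(d-1)$-simplex of some $K$, and let $z\in\omega\times[0,1]$. Pull back the Euclidean metric by $D\Psi_z$. By (4), this gives a compact family of split metrics $g_z$ on $A\oplus\mathbb R$. The map $D\Psi_zJ_\delta$ is an isometry from $g_z^\delta$ to the Euclidean metric. By Lemma 6(a), for all small $\delta$,
$$D\Psi_zJ_\delta(T)\ \text{ is good for every $z$ and every model tent $T$.} \tag{6}$$

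Next let $\omega\times[0,1]$ parametrize part of a wall, with $\dim\omega=d-2$. For fixed $t$, the coordinates $R$ and $\alpha$ are constant on the wall. So the derivatives of $\Psi$ along $\omega$ are orthogonal to both $\theta$ and $\varphi$. The vectors $\partial_t\Psi$ and $u_z$ lie in the plane spanned by $\theta$ and $\varphi$, and they are independent by (T).

The linear isomorphisms
$$(\xi,t,v)\mapsto D\Psi_z(\xi,t)+v\,u_z$$
therefore pull the Euclidean metric back to a compact family of split metrics $g_z$ on $A\oplus\mathbb R^2$. Replacing $(t,v)$ by $(\delta t,\delta v)$ in this formula gives an isometry from $g_z^\delta$. By Lemma 6(b), for all small $\delta$,
$$\bigl(D\Psi_zJ_\delta(T),\ u_z\bigr)\ \text{ is stable for every $z$ and every model tent $T$.} \tag{7}$$

Fix $\delta$, the reciprocal of an integer, so that (6) and (7) hold for all blocks and walls.

**Step 3: the mesh.** Take the $m$-th edgewise subdivision of every $K$, and divide $[0,1]$ into intervals of length $\delta/m$. Give the resulting prisms their staircase triangulations, using one vertex ordering in each block.

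These triangulations of the blocks fit together, and the frontier of each handle is a subcomplex. Add a cone over each of these subcomplexes. We obtain a simplicial complex $L_m$ and a homeomorphism $\Phi:|L_m|\to P$. It equals $\Psi$ on the blocks, and is extended linearly along the rays from $o$ on the handles. The preimage of each facet of $P$ is a subcomplex.

Let $\Phi_m$ be the map that agrees with $\Phi$ at the vertices and is affine on each simplex. This is the secant approximation of smooth triangulation theory [M].

*Claim: for large $m$, the map $\Phi_m$ sends every $d$-simplex of $L_m$ onto a good simplex, with the same orientation as $\Phi$.*

Suppose not, and take an offending simplex for each of infinitely many $m$. It is either a simplex of a block, or the cone over a $(d-1)$-simplex of a wall or a cap. The simplex of the block, wall or cap in question has the form $z_m+m^{-1}\Delta$, where $\Delta$ is $J_\delta(T)$ or $\omega'\times\{0\}$. Pass to a subsequence on which the type of simplex, the block, $\omega$ and $\Delta$ are fixed, and $z_m\to z$.

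Apply the similarity $p\mapsto m(p-\Psi(z_m))$. By Taylor's theorem, the rescaled simplex $\Phi_m(z_m+m^{-1}\Delta)$ converges to $D\Psi_z(\Delta)$.

For a block simplex, the limit is good by (6). So the simplex is good for large $m$, by Lemma 3(c). The derivative of $\Phi_m$ on it tends to the invertible map $D\Psi_z$, so the orientations agree.

For a cone, the rescaled apex is $m\,u_{z_m}$, which tends to infinity in the direction of $u_z$. The pair $(D\Psi_z(\Delta),u_z)$ is stable, by Step 1 or by (7). So the cone is good for large $m$.

To compare orientations on a cone, restrict $\Psi$ to its base. The map $(\lambda,z)\mapsto o+\lambda(\Psi(z)-o)$ has Jacobian
$$\lambda^{d-1}\det\bigl(\Psi(z)-o,\ D\Psi_z\bigr).$$
By (T), this determinant is bounded away from zero. The Jacobian for $\Phi_m$ is given by the same formula, with $\Psi$ replaced by its affine interpolant. The two determinants differ by $O(1/m)$, so the orientations agree. This contradiction proves the claim.

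**Step 4: the simplices dissect $P$.** By convexity, $\Phi_m\Phi^{-1}$ maps $P$ into $P$, and each facet of $P$ into itself. The straight-line homotopy to the identity is thus a homotopy of maps of the pair $(P,\partial P)$. So $\Phi_m\Phi^{-1}$ has degree one.

Take an interior point of $P$ that is not in the image of the $(d-1)$-skeleton under $\Phi_m$. By the claim, each of its preimages contributes $+1$ to the degree. It therefore has exactly one preimage.

Hence the images of the $d$-simplices of $L_m$ have disjoint interiors and cover $P$. They are all good, so $P$ is good.

This proves $\mathrm H(d)$ for all $d$. Every convex polytope can be triangulated, so every convex polytope is good. The bound on compact families follows from Lemma 3(c). ∎

## 7. Proof of Theorem 2

For a small simplex in $\mathbb S^d$ or $\mathbb H^d$, define centres using nearest-point projections onto the totally geodesic spans of the faces.

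Lemma 3(a) remains true. In the standard model in $\mathbb R^{d+1}$, the feet along a complete flag are positive multiples of the orthogonal projections $v_0,\dots,v_d$ of the centre onto a flag of linear subspaces. The vectors $v_0,\,v_1-v_0,\dots,v_d-v_{d-1}$ form an orthogonal basis. In the corresponding coordinates $y_0,\dots,y_d$, with $y_{d+1}=0$, the simplex spanned by the feet has the facets $y_i=y_{i+1}$. Facets whose indices differ by at least two are therefore orthogonal.

For the first assertion, it suffices to treat a compact simplex $S$, contained in an open hemisphere in the spherical case. Use the gnomonic chart or the Klein model. Then $S$ is an affine simplex carrying a smooth Riemannian metric $(g_x)$, and totally geodesic subspaces are affine.

We claim that for large $m$, every $d$-simplex of the $m$-th edgewise subdivision of $S$ has an orthoscheme dissection. Otherwise there is a sequence of exceptions $x_m+m^{-1}\omega'$, with $\omega'$ fixed and $x_m\to x$.

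By Theorem 1, dissect $\omega'$ into orthoschemes $\sigma_i$ for the constant inner product $g_x$. Choose interior points $c_i\in\sigma_i$. The rescaled distances satisfy
$$m\operatorname{dist}(x_m+\xi/m,\ x_m+\eta/m)\longrightarrow|\xi-\eta|_{g_x},$$
uniformly on bounded sets. So the rescaled feet of the perpendiculars from $x_m+c_i/m$ to the spans of the faces of $x_m+\sigma_i/m$ converge to the Euclidean feet.

By Lemma 3(b), $x_m+c_i/m$ is a centre of $x_m+\sigma_i/m$ for all $i$ and all large $m$. This contradiction proves the first assertion.

Finally, let $P\subset\mathbb H^d$ have finite volume. Place one of its ideal vertices at $\infty$ in the upper half-space model. Above a large height, $P$ is a vertical prism over a compact Euclidean $(d-1)$-polytope. Dissect that polytope into orthoschemes.

Over each orthoscheme, with vertices $q_1,\dots,q_d$ in path order, take the region above a large hemisphere centred at $q_1$. This region is a simplex with one ideal vertex. Let $F_0$ be its facet on the hemisphere, and let $F_i$ be the vertical facet opposite $q_i$. The hemisphere is orthogonal to every vertical hyperplane through $q_1$. Hence $F_i\perp F_j$ whenever $|i-j|\ge2$, and the simplex is an orthoscheme.

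Remove these orthoschemes inside disjoint horoballs at all the ideal vertices. The closure of what remains is a finite union of compact convex polytopes with disjoint interiors, and the first assertion applies to each of them. ∎
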